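\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\A{\mathcal A}
\def\fa{\mathfrak a}
\def\fg{\mathfrak g}
\def\la{\lambda}
\def\e{\varepsilon}
\def\al{\alpha}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Matrix cocycles over diagonal actions]
{Rigidity of matrix cocycles over higher rank diagonal actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G/\Gamma$ be a compact quotient of a semisimple Lie group, with a
diagonal action of $\R^k$ that has rank at least two in each simple factor.
We show that every H\"older $GL(d,\R)$ cocycle over this action is H\"older
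cohomologous to a constant one, up to a bounded representation of the lattice.
No smallness or bunching is assumed. We deduce that every H\"older equivariant
map from $G/\Gamma$ to a manifold with a smooth $\R^k$ action is smooth.
The central step is to show that the Lyapunov exponents of such a cocycle
do not depend on the invariant measure.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected semisimple Lie group with finite center, $\Gamma$ a
cocompact lattice, and $X=G/\Gamma$. An abelian subalgebra $\fa\cong\R^k$ of
the Lie algebra $\fg$, with $\mathrm{ad}\,\fa$ diagonalizable over $\R$, defines
a {\em diagonal action} $ax=\exp(a)x$ on $X$. We ask whether a H\"older
{\em cocycle} $\A:\fa\times X\to GL(d,\R)$, that is, a solution of
\begin{equation}\label{cocycle}
\A(a+b,x)=\A(a,bx)\,\A(b,x),
\end{equation}
must have the form $\A(a,x)=C(ax)\,c(a)\,C(x)^{-1}$, where $c$ is a
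homomorphism and $C$ is H\"older, possibly on a cover of $X$.

For a single hyperbolic flow this is far from true. Katok and Spatzier
\cite{KS1,KS2} discovered that in higher rank the answer is positive for
$\R^l$-valued cocycles: H\"older ones over Weyl chamber flows, and smooth ones
over their restrictions. Their harmonic analysis needs an Abelian target.
A geometric method, based on holonomies along stable leaves, was introduced
for toral actions in \cite{KNT} and developed for diagonal actions in
\cite{DK,V,VW}; see the book \cite{KN} for an account of the problem. It allows
non-Abelian targets, but only when the holonomies are known to converge. For
this reason the cocycle has been assumed close to the identity or, as in
\cite{DX}, bunched. To our knowledge the question has been open for general
matrix cocycles, even over the Weyl chamber flow on $SL(3,\R)/\Gamma$.

In this paper we answer it with no assumption on the size of the cocycle. The
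same obstacle in the Liv\v{s}ic theorem was removed by Kalinin \cite{K}. His
idea is that the measurable Lyapunov norm along a regular orbit controls the
cocycle along every orbit that shadows it. This carries information from
periodic orbits to all invariant measures, and then to all points. Here we have
no information on periodic orbits, and the action need not be Anosov. We apply
the same idea with Haar typical orbits in place of the periodic ones.

\vskip.2cm
\noindent{\bf Definition.} A diagonal action has {\em higher rank} if the
projection of $\fa$ to each simple ideal of $\fg$ has dimension at least two.

\vskip.2cm
\noindent{\bf Definition.} A {\em H\"older linear extension} consists of a
H\"older family of $d$-dimensional subspaces $E_x\subset\R^D$, $x\in X$, and
linear isomorphisms $\A(a,x):E_x\to E_{ax}$ satisfying \eqref{cocycle}. These
are continuous in $(a,x)$ and H\"older in $x$, uniformly for bounded $a$.
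\vskip.2cm

Any plane of diagonal matrices in $\mathfrak{sl}(n,\R)$, $n\ge3$, gives a higher
rank action. Matrix cocycles are the extensions with $E_x=\R^d$. We denote by
$\tilde G$ the universal cover of $G$ and by $\tilde\Gamma$ the preimage of
$\Gamma$. Our main result is the following.

\begin{theorem}\label{main}
Let $(E,\A)$ be a H\"older linear extension of a higher rank diagonal action.
Then there exist a bounded representation $\rho:\tilde\Gamma\to GL(d,\R)$, a
continuous representation $c:\fa\to GL(d,\R)$ commuting with $\rho$, and a
H\"older family of isomorphisms $C(g):\R^d\to E_{g\tilde\Gamma}$ such that
\begin{equation}\label{C}
\A(a,g\tilde\Gamma)=C(\exp(a)g)\,c(a)\,C(g)^{-1}
\quad\text{and}\quad C(g\gamma)=C(g)\rho(\gamma)
\end{equation}
for all $a\in\fa$, $g\in\tilde G$, $\gamma\in\tilde\Gamma$. If the extension is
$C^\infty$, then so is $C$.
\end{theorem}

\noindent{\bf Remark.} Every such pair $(\rho,c)$ arises from an extension,
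namely the flat bundle $\tilde G\times_\rho\R^d$. We show in Section
\ref{proof-main} that the extension determines the pair up to conjugacy, so the
theorem is a complete classification. If $\rho$ has finite image, then $\A$ is
cohomologous to a constant on a finite cover of $X$. The H\"older exponent that
we obtain for $C$ may be smaller than that of $\A$.

\vskip.2cm
\noindent{\bf Remark.} If a matrix cocycle takes values in a real algebraic
subgroup of $GL(d,\R)$, then $C$, $c$ and $\rho$ can be taken in that subgroup.
This is also shown in Section \ref{proof-main}.
\vskip.2cm

Since Theorem \ref{main} has no bunching assumption, it applies to jets of
arbitrary order. This gives a nonlinear result.

\begin{theorem}\label{smooth}
Consider a higher rank diagonal action of $\fa$ on $X$ and any $C^\infty$ action
of $\fa$ on a manifold $\mathcal N$. Then every H\"older equivariant map
$h:X\to\mathcal N$ is $C^\infty$ and has constant rank. In particular, if $h$ is
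a homeomorphism, then it is a $C^\infty$ diffeomorphism.
\end{theorem}

Suppose that $\fa$ is maximal and that the maximal compact subgroup $M$ of its
centralizer acts freely on $X$. The induced action on $M\backslash X$ is the
{\em Weyl chamber flow}.

\begin{corollary}\label{weyl}
If a $C^\infty$ action of $\R^k$ has an Anosov element and is topologically
conjugate to a higher rank Weyl chamber flow, then the conjugacy is a $C^\infty$
diffeomorphism.
\end{corollary}

For $C^1$-small perturbations of the Weyl chamber flow, smoothness of the
conjugacy is due to Katok and Spatzier \cite{KS3}. The corollary is a semisimple
counterpart of the global results on nilmanifolds in \cite{FKS,RW}.

Both theorems rest on the following uniform estimates, which supply the
missing holonomies.

\begin{theorem}\label{split}
A H\"older linear extension of a higher rank diagonal action has an invariant
H\"older splitting $E=\bigoplus E^i$, with distinct functionals
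$\chi_i\in\fa^*$, such that for every $a\in\fa$ and $\e>0$
\begin{equation}\label{growth}
\|\A(na,x)|_{E^i_x}\|\le C_{a,\e}\,e^{n(\chi_i(a)+\e)}
\qquad\text{for all }x\in X,\ n\in\N .
\end{equation}
\end{theorem}

Its proof starts from our last result, in which $m$ denotes the Haar probability
measure on $X$. No classification of invariant measures for diagonal actions is
needed.

\begin{theorem}\label{exponents}
For a H\"older linear extension of a higher rank diagonal action, the Lyapunov
exponents of each $a\in\fa$ with respect to any ergodic $\fa$-invariant measure
are the same, with multiplicities, as those with respect to $m$.
\end{theorem}

\noindent{\bf Remark.} Besides \cite{K}, we use several ideas from earlier work.
Assembling stable holonomies into a central extension of $G$ comes from
\cite{DK,V,VW}. Averaging measures along root subgroups while keeping track of
exponents comes from Brown, Fisher and Hurtado \cite{BFH}. Over hyperbolic
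systems, DeWitt and Gogolev \cite{DG} obtained dominated splittings from
constant periodic data. The proof of Theorem \ref{smooth} is a version, on jets,
of the normal form method of \cite{GK,KS3}.

\section{Cocycles over diagonal actions}\label{preliminaries}

From now on the action has higher rank, and we write $G$ and $\Gamma$ for
$\tilde G$ and $\tilde\Gamma$. This does not change $X$. Both groups have
property (T) \cite{BHV}, so $\Gamma$ has no nontrivial homomorphism to $\R$.
All measures on $X$ are probability measures.

\subsection{Diagonal actions}

Write $\fg=\mathfrak l\oplus\bigoplus_{\al\in\Sigma}\fg_\al$, where
$\mathfrak l$ is the centralizer of $\fa$ and $\Sigma\subset\fa^*$ is the set of
nonzero weights, called {\em roots}. An element $a\in\fa$ is {\em regular} if no
root vanishes on it. The components of the regular set are the {\em chambers}.
We set
$$
g^a=\exp(a)\,g\exp(-a)\qquad\text{and}\qquad
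N_a=\exp\Big(\bigoplus_{\al(a)<0}\fg_\al\Big).
$$
Let $L_a$ be the identity component of the centralizer of $a$. It normalizes
$N_{\pm a}$, and multiplication $N_{-a}\times L_a\times N_a\to G$ is a
diffeomorphism onto an open set. For regular $a$ the group $L_a=L$ does not
depend on $a$ and commutes with the action.

We fix an inner product on $\fg$ for which the weight spaces are orthogonal, and
use the associated right-invariant metric on $G$ and its quotient on $X$. For
$u=\exp Y\in N_a$ put $|u|=|Y|$. Then $\dist(ux,x)\le|u|$. If $a$ is regular,
then $|u^{na}|\le e^{-\sigma n}|u|$ for $n\ge0$, where
$\sigma=\sigma(a)=\min_\al|\al(a)|$.

\begin{lemma}\label{brackets}
Let $\al\in\Sigma$. The spaces $\fg_\beta$ with $\beta\notin\R\al$ generate
$\fg$. Moreover, $\fg_\al$ is spanned by the spaces
$[\fg_\beta,\fg_{\al-\beta}]$ with $\beta\notin\R\al$.
\end{lemma}

\begin{proof}
Let $\mathfrak q=\bigoplus_{\beta\notin\R\al}\fg_\beta$. The centralizer of
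$\ker\al$ is complementary to $\mathfrak q$ and normalizes it, so
$\mathfrak q+[\mathfrak q,\mathfrak q]$ is an ideal. By the higher rank
assumption it meets every simple ideal, and hence equals $\fg$. The second claim
follows by taking components of weight $\al$.
\end{proof}

Every regular element is exponentially mixing on smooth functions with respect
to $m$ \cite{KS1,KM}. We need the following standard consequence.

\begin{lemma}\label{dense}
Let $a$ be regular and $fx=ax$. There is $\kappa>0$ such that for all large $n$
and all $x,z\in X$, some $u\in N_{-a}$ satisfies $|u|\le e^{-\kappa n}$ and
$\dist(f^n(ux),z)\le e^{-\kappa n}$.
\end{lemma}

\begin{proof}
Apply exponential mixing to bump functions. For small $\kappa$ and large $n$ we
get a point $y$ within $e^{-2\kappa n}$ of $x$ such that $f^ny$ is within
$e^{-2\kappa n}$ of $z$. Write $y=s\ell ux$ with $s\in N_a$, $\ell\in L$,
$u\in N_{-a}$ of size $O(e^{-2\kappa n})$. Then $f^ny=s^{na}\ell f^n(ux)$, and
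the claim follows.
\end{proof}

We also use two equidistribution theorems. By Ratner's theorem \cite{R}, for
every root vector $Y$ and every measure $\nu$ on $X$ the limit
$$
\mathsf M_Y\nu=\lim_{T\to\infty}\frac1T\int_0^T\exp(sY)_*\nu\,ds
$$
exists. Next, $X$ is a finite cover of $\bar X=\Ad G/\Ad\Gamma$. Let
$Y_1,\dots,Y_i$ be root vectors and $\bar x\in\bar X$. Shah's theorem
\cite[Corollary 1.1]{Sh} states that the averages of
$\exp(s_iY_i)\cdots\exp(s_1Y_1)\bar x$ over boxes
$[0,T_1]\times\dots\times[0,T_i]$ converge, as all sides tend to infinity, to a
measure invariant under each of these one-parameter subgroups. The iterated
limit exists and therefore equals this joint limit. Integrating over $\bar x$,
we conclude that for any $\nu$
\begin{equation}\label{shah}
\begin{gathered}
\text{the projection of }\mathsf M_{Y_i}\cdots\mathsf M_{Y_1}\nu
\text{ to }\bar X\\
\text{is invariant under }\exp(\R Y_1),\dots,\exp(\R Y_i).
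\end{gathered}
\end{equation}

\subsection{Lyapunov exponents and adapted norms}

We extend $\A(a,x)$ by zero on $E_x^\perp$ and regard it as a $D\times D$ matrix,
$\theta$-H\"older in $x$. Let $\A_j=\wedge^j\A$ be the induced extension on
$\wedge^jE$. For a measure $\nu$ invariant under an element $a$, the number
$$
\la_j(a,\nu)=\inf_n\frac1n\int\log\|\A_j(na,x)\|\,d\nu(x)
$$
is the integral of the sum of the $j$ largest exponents. It is affine and upper
semicontinuous in $\nu$. If $\nu$ is $\fa$-invariant and ergodic, the Oseledets
theorem for $\R^k$ actions \cite{KN} gives functionals
$\chi^\nu_1,\dots,\chi^\nu_d\in\fa^*$, listed with multiplicity, and a
corresponding measurable $\fa$-invariant splitting. The exponents of $a$ are the
numbers $\chi_i^\nu(a)$.

When $a$ and $j$ are fixed we write $fx=ax$, $B(x,n)=\A_j(na,x)$ and
$B(x)=B(x,1)$. We will often use the following consequence of the ergodic
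theorem. If $K>0$ is measurable and $\log K\circ f-\log K$ is bounded, then $K$
is {\em tempered}: $\frac1n\log K(f^nx)\to0$ almost everywhere as
$n\to\pm\infty$.

\vskip.2cm
\noindent{\bf Definition.} Let $\nu$ be $f$-invariant. A measurable family of
norms on the spaces $\wedge^jE_x$ is {\em adapted with rate $\la$} if, for some
$c_0>0$ and $\nu$-almost every $x$,
$$
c_0\|v\|_x\le\|B(x)v\|_{fx}\le e^\la\|v\|_x .
$$

If $\nu$ is ergodic and $\la>\la_j(a,\nu)$, then
$\sum_{n\ge0}e^{-\la n}|B(x,n)v|$ is such a norm. We extend an adapted norm to
$\wedge^j\R^D$ by adding the Euclidean length of the normal component. The best
constant comparing it with the Euclidean norm on $\wedge^jE_x$ changes by a
bounded factor under $f$. Hence there is a tempered $K\ge1$ with
$K(x)^{-1}|v|\le\|v\|_x\le K(x)|v|$ on $\wedge^j\R^D$.

The next two lemmas are versions of Lemmas 3.1 and 3.3 of \cite{K}.

\begin{lemma}\label{upper}
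Given an adapted norm with rate $\la$ and $\sigma>0$, there is a measurable,
almost everywhere finite function $R\ge K$ such that, for $x$ in an invariant
set of full measure,
$$
\|B(y,n)\|\le R(x)\,R(f^nx)\,e^{n\la}
$$
whenever $\dist(f^ix,f^iy)\le4e^{-\sigma\min\{i,n-i\}}$ for $i=0,\dots,n$.
\end{lemma}

\begin{proof}
From the norm at $f^ix$ to the norm at $f^{i+1}x$, the matrix $B(f^iy)$ has
operator norm at most
$e^\la\big(1+c_1K(f^ix)K(f^{i+1}x)\dist(f^ix,f^iy)^\theta\big)$. Multiplying
these bounds, we see that we can take
$$
R(x)=K(x)\exp\Big(4c_1\sum_{i\in\Z}K(f^ix)K(f^{i+1}x)\,
e^{-\sigma\theta|i|}\Big).
$$
The series converges because $K$ is tempered.
\end{proof}

\begin{lemma}\label{cone}
Let $\nu$ be ergodic for $f$. For $\nu$-almost every $x$ and every $y$ such that
$\dist(f^nx,f^ny)\to0$ exponentially,
$$
\liminf_{n\to\infty}\frac1n\log\|B(y,n)\|\ge\la_j(a,\nu).
$$
\end{lemma}

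\begin{proof}
Put $\la=\la_j(a,\nu)$. Write $v=v'+v''$, where $v'$ lies in the top Oseledets
space and $v''$ in the sum of the other Oseledets spaces and the normal space.
For small $\e$ the usual Lyapunov norm is comparable to the Euclidean norm by a
tempered function and satisfies
$$
\|B(x)v'\|_{fx}\ge e^{\la-\e}\|v'\|_x,\qquad
\|B(x)v''\|_{fx}\le e^{\la-3\e}\|v''\|_x .
$$
Measured in these norms along the orbit of $x$, the difference
$B(f^iy)-B(f^ix)$ tends to zero. So for large $i$ the matrices $B(f^iy)$
preserve the cones $\|v''\|\le\|v'\|$, and on these cones they multiply $\|v'\|$
by at least $e^{\la-2\e}$. The finitely many initial factors are isomorphisms
between the fibers and do not affect the growth rate.
\end{proof}

\subsection{Lifts of stable subgroups}

We will use the next proposition twice, for measurable holonomies and for
continuous ones.

\begin{proposition}\label{lift}
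Let $\mathcal G$ be a Hausdorff topological group and $\pi:\mathcal G\to G$ a
continuous homomorphism. Suppose that $H$ maps the union of the groups $N_a$,
$a$ regular, to $\mathcal G$, that $H$ is a continuous homomorphism on each
$N_a$, and that $\pi(H(u))=u$. Let $Z$ be the group of elements of $\ker\pi$
commuting with every $H(u)$. If $Z$ is a Lie group, then $H$ extends to a
continuous homomorphism $\Psi:G\to\mathcal G$ with $\pi\circ\Psi=\mathrm{id}$.
\end{proposition}

\begin{proof}
Let $\mathcal H$ be the group generated by the elements $H(u)$. We say that
$T\in\mathcal H$ {\em respects} $u$ if
$TH(u)T^{-1}=H(\pi(T)u\pi(T)^{-1})$. Let $\mathcal L$ be the group of those
$T\in\mathcal H$ that project into $L$ and respect every $N_a$.

We first note that if $\pi(T)\in L$ and, for some root $\al$, the element $T$
respects $\exp\fg_\beta$ for all $\beta\notin\R\al$, then $T\in\mathcal L$.
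Indeed, the elements of $N_a$ respected by $T$ form a closed subgroup. Two
linearly independent roots are both negative on some regular $a$, so $T$ also
respects the one-parameter subgroups generated by brackets of the corresponding
root vectors. By Lemma \ref{brackets}, such brackets span the remaining root
spaces.

Put $\Omega_a=H(N_{-a})\,\mathcal L\,H(N_a)$, and let
$O=\bigcap_aN_{-a}LN_a$, where $a$ ranges over regular elements. This is a
neighborhood of the identity. We claim that
\begin{equation}\label{wall}
\text{if }T\in\Omega_a\text{ and }\pi(T)\in O,\text{ then }T\in\Omega_b
\text{ for every regular }b .
\end{equation}
It suffices to consider adjacent chambers. Let $t$ be a generic point of their
common wall, which lies in some $\ker\al$. With $U=N_a\cap N_{-b}$ and
$V=N_{-a}\cap N_b$, both contained in $L_t$, we have
$$
N_a=UN_t,\quad N_b=VN_t,\quad N_{-a}=N_{-t}V,\quad N_{-b}=N_{-t}U .
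$$
Hence all elements of $H(U)$ and $H(V)$ respect $N_t$ and $N_{-t}$. By the
previous paragraph, any product of such elements that projects into $L$ belongs
to $\mathcal L$. Now write
$$
T=H(n')H(v)H(u)\,S\,H(n)\quad\text{and}\quad \pi(T)=n_1'u_1v_1\ell_1n_1,
$$
with $n,n_1\in N_t$, $n',n_1'\in N_{-t}$, $u,u_1\in U$, $v,v_1\in V$,
$S\in\mathcal L$ and $\ell_1\in L$. Uniqueness of the decomposition in
$N_{-t}L_tN_t$ gives $vu\,\pi(S)=u_1v_1\ell_1$. Therefore
$S'=H(v_1)^{-1}H(u_1)^{-1}H(v)H(u)$ lies in $\mathcal L$, and
$T=H(n'u_1)H(v_1)S'S\,H(n)\in\Omega_b$. This proves \eqref{wall}.

Call a word $u_p\cdots u_1$ with letters in the groups $N_a$ {\em short} if all
its partial products $u_i\cdots u_1$ lie in $O$. By \eqref{wall} and induction,
its lift $H(u_p)\cdots H(u_1)$ lies in every $\Omega_a$. If the word represents
the identity, the lift lies in $\mathcal L\cap\ker\pi\subset Z\cap\mathcal H$,
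and hence in the center $Z_0$ of $Z$.

Root vectors generate $\fg$. By Chow's theorem, for suitable root vectors $Y_i$
the map $s\mapsto\exp(s_pY_p)\cdots\exp(s_1Y_1)$ is a submersion at a point where
all partial products are as close to the identity as we wish. Appending the
inverse word, we may assume that the value at this point is the identity. A
smooth local section of this map, followed by lifting, gives a continuous local
section $\Phi$ of $\pi$ with values in $\mathcal H$. For small $g,g'$ and
$u\in N_a$, the elements $\Phi(gg')^{-1}\Phi(g)\Phi(g')$ and $\Phi(u)^{-1}H(u)$
are lifts of short words representing the identity, so they lie in $Z_0$.

Let $\hat G=\mathcal HZ_0$. Since $G$ is simply connected, the local
homomorphism $g\mapsto\Phi(g)Z_0$ extends to a homomorphism $G\to\hat G/Z_0$.
It sends each $u\in N_a$ to $H(u)Z_0$, so it is onto and is inverse to the map
induced by $\pi$. Thus $\hat G$ is a central extension of $G$ by $Z_0$, locally
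homeomorphic to $G\times Z_0$. It is therefore a Lie group \cite{MZ}. Since
$\fg$ is semisimple, $d\pi$ maps $[\hat\fg,\hat\fg]$ isomorphically onto $\fg$.
The inverse integrates to a homomorphism $\Psi:G\to\hat G$. By Lemma
\ref{brackets} we have $dH(\fg_\al)\subset[\hat\fg,\hat\fg]$ for every root, so
$\Psi$ extends $H$.
\end{proof}

\section{Proof of Theorem \ref{exponents}}\label{proof-exponents}

We call $a$ {\em generic} if it is regular and distinct functionals $\chi_i^m$
take distinct values on it. We call $j$ a {\em gap index} for $a$ if $j=d$ or if
the $j$-th largest of the numbers $\chi^m_i(a)$ is greater than the next one.
In the next two propositions $a$ is generic, $j$ is a gap index, and
$\la=\la_j(a,m)$. The top Oseledets space of $B$ for $m$ is then a line, and
this line field is $\fa$-invariant.

We begin by showing that the growth along this line has no fluctuations.
Measurable scalar cocycles of similar regularity were studied in \cite{KRH}.

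\begin{proposition}\label{exact}
There is a measurable nonvanishing section $\mathbf e$ of the top line such
that $B(x)\mathbf e(x)=\pm e^\la\,\mathbf e(fx)$ for $m$-almost every $x$.
\end{proposition}

\begin{proof}
Let $\mathbf e_0(x)$ be a measurable unit vector in the top line, and $P_x$ the
orthogonal projection to $\mathbf e_0(x)^\perp$. We first estimate the variation
of this line, as in \cite{ABF}. Put $B_n(x)=B(f^{-n}x,n)$ and
$$
J(x)=1+\sup_{n\ge0}\,e^{\kappa n}\,\|P_xB_n(x)\|\,/\,\|B_n(x)\| .
$$
For small $\kappa>0$ this is finite almost everywhere, because the quotient by
the top line has smaller exponents. For each $b\in\fa$ we have
$B_n(bx)=\A_j(b,x)B_n(x)\A_j(-b,f^{-n}bx)$. Hence $J(bx)/J(x)$ is bounded above
and below, and $J$ is tempered for every element of $\fa$.

For $n\ge1$ we have
$\|B_n(x)-B_n(y)\|\le e^{c_2n}\dist(x,y)^\theta\,\|B_n(x)\|$. Given nearby $x$
and $y$, take the largest $n$ with $e^{c_2n}\dist(x,y)^\theta\le e^{-\kappa n}$.
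Let $w=B_n(x)v/\|B_n(x)\|$, where $v$ is a unit vector realizing the norm. Then
$|P_xw|\le J(x)e^{-\kappa n}$ and $|P_yw|\le3J(y)e^{-\kappa n}$. So the angle
between the top lines at $x$ and $y$ is at most
$c_3(J(x)+J(y))\dist(x,y)^\eta$ for some $\eta>0$. Consequently the additive
cocycle $\varphi(b,x)=\log|\A_j(b,x)\mathbf e_0(x)|$ satisfies
\begin{equation}\label{lusin}
|\varphi(b,x)-\varphi(b,y)|\le C_b\,(J(x)+J(y))\dist(x,y)^\eta
\end{equation}
on a set of full measure.

For regular $b$ and $u\in N_b$ define
\begin{equation}\label{Fu}
F_u(x)=\lim_{n\to\infty}\big(\varphi(nb,x)-\varphi(nb,ux)\big).
\end{equation}
By \eqref{lusin} the limit exists almost everywhere, and
$$
|F_u(x)|\le C_b\,|u|^\eta\big(J'(x)+J'(ux)\big),\qquad
J'(x)=\sum_{n\ge0}e^{-\sigma(b)\eta n}J((nb)x)<\infty .
$$
Thus $F_u\to0$ in measure as $|u|\to0$. Clearly $F_{uv}(x)=F_u(vx)+F_v(x)$.
For any $b'\in\fa$ the cocycle identity gives
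\begin{equation}\label{Feq}
F_{u^{b'}}(b'x)-F_u(x)=\varphi(b',ux)-\varphi(b',x),
\end{equation}
since $\varphi(b',(nb)x)-\varphi(b',(nb)ux)\to0$. If $b'$ is regular and also
$u\in N_{b'}$, apply \eqref{Feq} to $nb'$ and let $n\to\infty$. This shows that
\eqref{Fu} does not depend on the choice of $b$.

Let $\mathcal G$ be the group of pairs $(g,F)$, where $g\in G$ and $F$ is a
measurable function modulo null sets. They compose as the maps
$(x,r)\mapsto(gx,r+F(x))$, and we use the topology of convergence in measure.
Proposition \ref{lift} applies to $H(u)=(u,F_u)$, with $Z$ the group of
constants. Hence $F_u$ extends to a measurable cocycle $F_g$ over the action of
$G$ on $G/\Gamma$. Cohomology classes of such cocycles correspond to
homomorphisms $\Gamma\to\R$ \cite[Section 4.2]{Z}, which are trivial. So
$F_g=\psi\circ g-\psi$ for a measurable $\psi$.

Now \eqref{Feq} says that $\varphi(a,x)-\psi(fx)+\psi(x)$ is invariant under all
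the groups $N_b$, and hence is constant. Since $\varphi(a,\cdot)$ is bounded,
$e^\psi$ is tempered and the constant is $\la$. We take
$\mathbf e=e^\psi\mathbf e_0$.
\end{proof}

Proposition \ref{exact} gives an adapted norm whose rate is exactly $\la$, with
no loss of $\e$. This lets us apply Lemma \ref{upper} over an arbitrarily long
past and future, which is the main point of the next proof.

\begin{proposition}\label{lower}
Every $f$-invariant measure $\nu$ satisfies $\la_j(a,\nu)\ge\la$.
\end{proposition}

\begin{proof}
Let $\omega(x)$ be the covector that equals $1$ on $\mathbf e(x)$ and vanishes
on the other Oseledets spaces and on the normal space. Then
$\omega(fx)B(x)=\pm e^\la\omega(x)$. For $v=r\mathbf e(x)+w\in\wedge^jE_x$ with
$\omega(x)w=0$, set
$$
\|v\|_x=|r|+\sum_{n\ge0}e^{-\la n}|B(x,n)w| .
$$
This norm is adapted for $m$ with rate $\la$. Let $R$ be given by Lemma
\ref{upper} with $\sigma=\sigma(a)$, so that $|\mathbf e|\le R$ and
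$|\omega|\le R$. Choose $R_0$ with $m\{R\le R_0\}>1/2$. Let $X_0$ be an
$f$-invariant set of full measure on which all these objects are defined, and on
which forward and backward orbits visit $\{R\le R_0\}$ with frequency greater
than $1/2$.

Let $x,y\in X_0$ with $y=sx$, $s\in N_a$, $|s|\le1$. There is $l>0$ with
$R(f^lx)\le R_0$ and $R(f^ly)\le R_0$. By Lemma \ref{upper},
\begin{equation}\label{omega}
|\omega(y)|=e^{-l\la}\,|\omega(f^ly)B(y,l)|\le R_0^2\,R(x).
\end{equation}
If instead $y=ux$ with $u\in N_{-a}$, $|u|\le1$, the same argument in the past
gives
\begin{equation}\label{e}
|\mathbf e(y)|=e^{-l\la}\,|B(f^{-l}y,l)\,\mathbf e(f^{-l}y)|\le R_0^2\,R(x).
\end{equation}

Suppose now that $\la_j(a,\nu)<\la-3\e$ for some $\e>0$ and some $\nu$, which we
may take ergodic. By upper semicontinuity there is a compact neighborhood $L_0$
of the identity in $L$ such that $\la_j(a,\ell_*\nu)<\la-3\e$ and
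$\|\Ad\ell\|\le2$ for all $\ell\in L_0$. Choose independently $z$ with law
$\nu$, and the following elements uniformly: $\ell$ in $L_0$, $s,s'$ in the unit
ball of $N_a$, and $u,u'$ in the unit ball of $N_{-a}$. For $n\in\N$ put
$$
y=s\,\ell\,u^{-na}z,\qquad x=u'y,\qquad x'=s'f^ny=s's^{na}\ell\,u\,f^nz .
$$
The law of $y$ is absolutely continuous. The elements $u's\ell$ and
$s's^{na}\ell u$ of $G$ have bounded densities with compact support, uniformly
in $n$. They are independent of $u^{-na}z$ and of $f^nz$, respectively. So the
laws of $x$ and $x'$ have densities bounded uniformly in $n$. In particular,
$x,y,x'\in X_0$ almost surely, and by \eqref{omega} and \eqref{e}
$$
e^{n\la}=|\omega(f^ny)B(y,n)\mathbf e(y)|\le R_0^4\,R(x)R(x')\,\|B(y,n)\| .
$$
Hence $\|B(y,n)\|>e^{n(\la-\e)}$ with probability tending to one.

On the other hand, for $0\le i\le n$,
$$
f^iy=s^{ia}\,(\ell u\ell^{-1})^{(i-n)a}\,f^i(\ell z),
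$$
so $\dist(f^iy,f^i\ell z)\le3e^{-\sigma\min\{i,n-i\}}$. Fix $s,\ell,u$ and apply
Lemma \ref{upper} to the ergodic measure $\ell_*\nu$, with an adapted norm of
rate $\la-2\e$. It shows that $\|B(y,n)\|<e^{n(\la-\e)}$ for a set of $z$ whose
$\nu$-measure tends to one. Integrating over $s,\ell,u$ gives a contradiction.
\end{proof}

We now complete the proof of Theorem \ref{exponents}. Let $\nu$ be
$\fa$-invariant. The sequence $j\mapsto\la_j(a,\nu)$, with $\la_0=0$, is concave,
while $j\mapsto\la_j(a,m)$ is affine between gap indices. So Proposition
\ref{lower} and continuity in $a$ give
\begin{equation}\label{major}
\la_j(a,\nu)\ge\la_j(a,m)\qquad\text{for all }a\in\fa\text{ and all }j .
\end{equation}
Applying this to $-a$, we see that equality holds for $j=d$. We claim that
$$
\fa(\nu)=\{a\in\fa:\ \la_j(a,\nu)=\la_j(a,m)\text{ for all }j\}
$$
is a linear subspace. Suppose first that $\nu$ is ergodic. Let $p_i$ and $q_i$
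be the exponents of $a$ for $\nu$ and $m$ in decreasing order. Then
$$
Q_\nu(a):=\sum_i\chi_i^\nu(a)^2-\sum_i\chi_i^m(a)^2
=\sum_i(p_i-q_i)^2+2\sum_iq_i(p_i-q_i).
$$
The last sum is nonnegative by \eqref{major} and summation by parts. So $Q_\nu$
is a positive semidefinite quadratic form with zero set $\fa(\nu)$. For general
$\nu$, the set $\fa(\nu)$ is the zero set of the integral of these forms over the
ergodic components. This proves the claim.

Next let $Y\in\fg_\al$, $t\in\ker\al$ and $u=\exp(sY)$. Then $u_*\nu$ is
invariant under $t$. For every $a$ with $\al(a)<0$, Lemma \ref{cone} and Fatou's
lemma give
$$
\liminf_{n\to\infty}\frac1n\int\log\|\A_j(na,ux)\|\,d\nu(x)\ge\la_j(a,\nu).
$$
Both sides are Lipschitz in $a$. Letting $a\to t$ we get
$\la_j(t,u_*\nu)\ge\la_j(t,\nu)$. By upper semicontinuity,
$\la_j(t,\mathsf M_Y\nu)\ge\la_j(t,\nu)$. The measure $\mathsf M_Y\nu$ is
$\fa$-invariant, since $\fa$ only rescales the parameter $s$. Together with
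\eqref{major}, this yields
\begin{equation}\label{step}
\fa(\mathsf M_Y\nu)\cap\ker\al\subset\fa(\nu).
\end{equation}

Suppose that $\fa(\nu)\ne\fa$. We choose root vectors $Y_1,Y_2,\dots$ so that
$\fa(\nu_i)\ne\fa$, where $\nu_0=\nu$ and $\nu_i=\mathsf M_{Y_i}\nu_{i-1}$.
Assume that $Y_1,\dots,Y_i$ have been chosen and generate a proper subalgebra.
As $\fa(\nu_i)$ is a proper subspace, the roots $\al$ with
$\ker\al\subset\fa(\nu_i)$ are all proportional. By Lemma \ref{brackets}, some
other root space contains a vector $Y_{i+1}$ outside this subalgebra. By
\eqref{step}, $\fa(\nu_{i+1})\neq\fa$.

After finitely many steps the vectors $Y_1,\dots,Y_i$ generate $\fg$. By
\eqref{shah}, $\nu_i$ projects to Haar measure on $\bar X$. It is therefore
absolutely continuous, and equals $m$ by ergodicity. This contradicts
$\fa(\nu_i)\ne\fa$ and proves Theorem \ref{exponents}. \qed

\section{Proof of Theorem \ref{split}}\label{proof-split}

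Fix $a\in\fa$ and $j$. If $\mu$ is invariant under $a$, then
$\la_j(a,b_*\mu)=\la_j(a,\mu)$ for all $b\in\fa$. Averaging over large cubes in
$\fa$, and using upper semicontinuity and Theorem \ref{exponents}, we get
$\la_j(a,\mu)\le\la_j(a,m)$. The uniform growth rate of a continuous subadditive
sequence is the supremum of its growth rates over invariant measures \cite{S}.
So, as in \cite{K}, for every $\e>0$
\begin{equation}\label{above}
\|\A_j(na,x)\|\le C_{a,\e}\,e^{n(\la_j(a,m)+\e)}
\qquad\text{for all }x\in X,\ n\in\N .
\end{equation}

Now let $a$ be generic, $j$ a gap index, and $\la=\la_j(a,m)$. We show that for
every $\delta>0$
\begin{equation}\label{below}
\|B(x,n)\|\ge e^{n(\la-\delta)}\qquad\text{for all }x\in X
\text{ and all large }n .
\end{equation}
Suppose that $\|B(z,n)\|<e^{n(\la-\delta)}$ for some $z$ and a large $n$. Put
$N=pn$ and $r=e^{-\kappa N}$, with $\kappa$ from Lemma \ref{dense}. The H\"older
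constant of $B(\cdot,n)$ grows at most exponentially. So we can fix the integer
$p$, independently of $n$, so that $\|B(\cdot,n)\|\le2e^{n(\la-\delta)}$ on the
closed ball $W$ of radius $3r$ around $z$. By \eqref{above} with
$\e=\delta/(2p)$, for large $n$ we have
\begin{equation}\label{small}
\|B(y,N)\|\le\tfrac12e^{N\la}\qquad\text{for all }y\in W .
\end{equation}

Starting from $x_0=z$, use Lemma \ref{dense} to choose $u_l\in N_{-a}$ with
$|u_l|\le r$ such that $x_{l+1}=f^N(u_lx_l)$ is within $r$ of $z$. The points
$f^{-lN}x_l$ converge to a point $y$, and
$$
\dist(f^{lN}y,x_l)\le r\sum_{i\ge0}e^{-\sigma Ni}\le2r .
$$
Thus the forward $f^N$-orbit of $y$ stays in $W$, and $W$ supports an
$f^N$-invariant measure. Its average under $f$ is an $f$-invariant measure $\mu$,
and \eqref{small} gives $\la_j(a,\mu)<\la$. This contradicts Proposition
\ref{lower} and proves \eqref{below}.

For a gap index $j<d$, the ratio of the $j$-th to the $(j+1)$-th singular value
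of $\A(na,x)$ is
$$
\frac{\|\A_j(na,x)\|^2}{\|\A_{j-1}(na,x)\|\,\|\A_{j+1}(na,x)\|}.
$$
By \eqref{above} and \eqref{below} it grows exponentially, uniformly in $x$.
By \cite[Theorem A]{BG}, this is equivalent to the existence of a dominated
splitting of index $j$. Intersecting these splittings gives a continuous
splitting $E=\bigoplus E^i$. It agrees almost everywhere with the Oseledets
splitting of $m$, and so it is $\fa$-invariant.

The splitting is H\"older. Indeed, by domination the function $J$ in the proof
of Proposition \ref{exact} is bounded for small $\kappa$, so the angle estimate
there is uniform. This applies to the fast bundles of both $a$ and $-a$.
Finally, each $E^i$ is itself a H\"older linear extension, with a single
functional $\chi_i$ for $m$. Applying \eqref{above} to it with $j=1$ gives
\eqref{growth}. \qed

\section{Proof of Theorem \ref{main} and Theorem \ref{smooth}}\label{proof-main}

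We prove the H\"older part of Theorem \ref{main}, then Theorem \ref{smooth}, and
then deduce the smooth part of Theorem \ref{main}. We use twice the following
elementary fact. If maps converge uniformly at an exponential rate, and their
H\"older constants grow at most exponentially, then the limit is H\"older with
some positive exponent.

\subsection{The H\"older case of Theorem \ref{main}}

By Theorem \ref{split} we may treat each summand separately. So assume that
\eqref{growth} holds on all of $E$ with one functional $\chi$. Let $\Pi_x$ be the
orthogonal projection to $E_x$. For regular $a$ and $u\in N_a$ define the
holonomy
$$
H_u(x)=\lim_{n\to\infty}\A(-na,f^nux)\,\Pi_{f^nux}\,\A(na,x):\ E_x\to E_{ux}.
$$
By \eqref{growth} for $a$ and $-a$, consecutive terms differ by
$O\big(e^{2\e n}(e^{-\sigma n}|u|)^\theta\big)$. So the limit exists, is H\"older
in $(u,x)$ for bounded $u$, and satisfies
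\begin{equation}\label{hol}
\|H_u(x)-\Pi_{ux}|_{E_x}\|=O(|u|^\theta).
\end{equation}
For the same reason, replacing $\Pi_{f^nux}$ by maps $E_{f^nx}\to E_{f^nux}$
that are exponentially close to it does not change the limit. This gives
\begin{equation}\label{holeq}
H_{uv}(x)=H_u(vx)H_v(x),\qquad \A(b,ux)H_u(x)=H_{u^b}(bx)\A(b,x)
\end{equation}
for $u,v\in N_a$ and $b\in\fa$. Suppose that $u$ also lies in $N_b$ for a regular
$b$. The second identity for $nb$, together with \eqref{hol} and \eqref{growth},
shows that $b$ defines the same holonomy.

Let $\mathcal G$ be the group of pairs consisting of $g\in G$ and a continuous
automorphism of $E$ covering $x\mapsto gx$, with the uniform topology. The
holonomies define lifts of the groups $N_a$. A bundle endomorphism over the
identity that commutes with them is determined by its value at one point. So the
group $Z$ of Proposition \ref{lift} is the group of units of a finite-dimensional
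algebra, and is a Lie group. We obtain a continuous action $\Psi$ of $G$ on $E$
extending the holonomies. Locally, $g$ is a product of elements of root
subgroups depending smoothly on $g$. Hence $\Psi$ is locally H\"older in $(g,x)$.

Write $\A(a)$ for the automorphism of $E$ given by the cocycle. By \eqref{holeq},
the identity $\A(a)\Psi(g)\A(a)^{-1}=\Psi(g^a)$ holds on generators of $G$, and
hence for all $g$. Thus $\Psi(\exp(-a))\A(a)$ covers the identity, commutes with
$\Psi(G)$, and is multiplicative in $a$. Identify the fiber over the point
$\Gamma$ with $\R^d$. Let $c(a)$, $\rho(\gamma)$ and $C(g)$ be the restrictions
to this fiber of $\Psi(\exp(-a))\A(a)$, $\Psi(\gamma)$ and $\Psi(g)$. Then
\eqref{C} holds and $c$ commutes with $\rho$.

It remains to show that $\rho$ is bounded. Fix a regular $a$. Let $V$ be the sum
of the generalized eigenspaces of $c(a)$ for eigenvalues of a given modulus
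$e^\mu$. It is $\rho$-invariant and $|\det\rho|_V|=1$, so the Jacobian of
$C(g)|_V$ is bounded above and below. Comparing Jacobians in \eqref{C} and
\eqref{growth} gives $\mu=\chi(a)$. Hence the uniform norm of $\Psi(\exp ta)$
grows subexponentially as $t\to\pm\infty$. The Weyl conjugates of $a$ span a
maximal split subalgebra $\fa_0$, so $\|\Psi(\exp b)\|\le e^{o(|b|)}$ for
$b\in\fa_0$.

Let $\Gamma_0$ be the intersection of $\Gamma$ with the center of $G$. It has
finite index in the center, so the Cartan decomposition gives
$G=\Gamma_0\,\Omega\exp(\fa_0)\,\Omega$ for a compact set $\Omega$. The
$\fa_0$-component of $\gamma^n$ has size $O(n)$. Let $\rho'$ be an irreducible
subquotient of the complexification of $\rho$. On it, and on the associated
bundle, $\Gamma_0$ acts by scalars. These have modulus one because
$|\det\rho'|=1$. Hence $\|\rho'(\gamma^n)\|\le e^{o(n)}$ for each $\gamma$.
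So $\rho'$ has bounded traces, and is bounded by Burnside's theorem.

Thus $\rho(\Gamma)$ lies in a block triangular group with compact diagonal
blocks. Its closure is amenable and has property (T), so it is compact. \qed

\vskip.2cm
In particular, $C$ and $C^{-1}$ are bounded and uniformly H\"older on $G$.

\begin{lemma}\label{constant}
Let $\al$ be a root and $c$ a continuous representation of $\ker\al$ on a
finite-dimensional space $V$. Suppose that $\xi:G\to V$ is bounded and uniformly
H\"older, and that $\xi(\exp(t)g)=c(t)\xi(g)$ for $t\in\ker\al$. Then $\xi$ is
constant.
\end{lemma}

\begin{proof}
Splitting $V$, we may assume that all eigenvalues of $c(t)$ have modulus
$e^{\mu(t)}$ for one functional $\mu$. If $\mu\ne0$, boundedness gives $\xi=0$.
Otherwise $c$ grows at most polynomially. Given $v\in\exp\fg_\beta$ with
$\beta\notin\R\al$, choose $t\in\ker\al$ with $\beta(t)<0$. Then
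$$
\xi(vg)-\xi(g)=c(-nt)\big(\xi(v^{nt}\exp(nt)g)-\xi(\exp(nt)g)\big)\to0 .
$$
By Lemma \ref{brackets} such elements $v$ generate $G$.
\end{proof}

Let $\mathcal J:E\to E'$ be an equivariant H\"older bundle map between two
extensions. Let $C$ and $C'$ be as in Theorem \ref{main} for $E$ and $E'$.
Lemma \ref{constant} shows that
\begin{equation}\label{morphism}
C'(g)^{-1}\mathcal J(g\Gamma)\,C(g)\quad\text{does not depend on }g .
\end{equation}
Hence $\mathcal J$ has constant rank. Taking for $\mathcal J$ the identity, we
see that $(\rho,c)$ is unique up to conjugacy.

Suppose next that a matrix cocycle takes values in an algebraic subgroup. By
Chevalley's theorem, this subgroup is the stabilizer of a line $\Lambda$ in a
representation $\tau$ of $GL(d,\R)$. Apply \eqref{morphism} to the inclusion of
the invariant subbundle $X\times\Lambda$ in the extension $\tau\circ\A$. It
shows that the line $\tau(C(g))^{-1}\Lambda$ is constant. Since $C$ is the
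identity matrix at the identity of $G$, it takes values in the subgroup, and so
do $c$ and $\rho$. This justifies the two remarks after Theorem \ref{main}.

\subsection{Smoothness of equivariant maps}

Let $h:X\to\mathcal N$ be $\theta$-H\"older and equivariant. Fix a large integer
$r$ and put $S=\theta(r+1)$. Let $E_x$ be the dual of the space of $r$-jets of
functions at $h(x)$. Pushing forward by the action makes $E$ a H\"older linear
extension. We take $C$ and $c$ from the H\"older case of Theorem \ref{main}.
Write the model fiber as $\bigoplus V_i$, where all eigenvalues of $c(b)|_{V_i}$
have modulus $e^{\chi_i(b)}$.

Fix a Riemannian metric on $\mathcal N$. For nearby points $p,q\in h(X)$ and a
smooth function $\phi$, let $\langle T_p(q),\phi\rangle$ be the value at
$\exp_p^{-1}q$ of the degree $r$ Taylor polynomial of $\phi\circ\exp_p$. Then
$T_p(q)$ is a functional on $r$-jets at $p$, and
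\begin{equation}\label{taylor}
\phi(q)=\langle T_p(q),\phi\rangle
+O\big(\|\phi\|_{C^{r+1}}\dist(p,q)^{r+1}\big).
\end{equation}

Fix $Y\in\fg_\al$ and put $u_s=\exp(sY)$. For a small $s_0$ and $0<s\le s_0$ set
$$
w(g,s)=C(g)^{-1}\,T_{h(g\Gamma)}\big(h(u_sg\Gamma)\big).
$$
This function is bounded and uniformly H\"older in $g$. Applying \eqref{taylor}
to $\phi$ and to its composition with the action of $b\in\fa$, we get
\begin{equation}\label{w}
w(\exp(b)g,\,e^{\al(b)}s)=c(b)\,w(g,s)+O_b(s^S),
\end{equation}
uniformly in $g$, whenever both sides are defined.

Choose $a$ with $\al(a)=-1$, and let $w_i$ be the component of $w$ in $V_i$. If
$\chi_i(a)\le-S$, iterating \eqref{w} from the scale $s_0$ gives
$w_i(g,s)=O(s^{S-1})$. In this case we set $\xi_i=0$. If $\chi_i(a)>-S$, then by
\eqref{w} the limit
$$
\xi_i(g,s)=\lim_{n\to\infty}c(-na)\,w_i(\exp(na)g,\,e^{-n}s)
$$
exists for every $s>0$, the convergence is exponential, and
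$w_i=\xi_i+O(s^S)$. The function $\xi_i(\cdot,s)$ is bounded and uniformly
H\"older, and $\xi_i$ satisfies \eqref{w} with no error term. By Lemma
\ref{constant} it does not depend on $g$. The exact form of \eqref{w} then gives
$\xi_i(s)=c(-(\log s)a)\,\xi_i(1)$.

Let $\mathcal F$ be the space of functions on $(0,\infty)$ spanned by the matrix
coefficients of $s\mapsto c(-(\log s)a)$. It is finite-dimensional, invariant
under dilations, and consists of analytic functions. Fix
$\phi\in C^\infty(\mathcal N)$, and for $x\in X$ put $F(s)=\phi(h(u_sx))$. By
\eqref{taylor} and the previous paragraph, for every $s_1\in\R$ there is
$p_{s_1}\in\mathcal F$ with
\begin{equation}\label{expansion}
F(s_1+s)=p_{s_1}(s)+O(s^{S-1}),\qquad 0<s\le s_0,
\end{equation}
uniformly in $x$ and $s_1$.

We now replace these expansions by polynomial ones. Suppose that
$p,q\in\mathcal F$ and $p(1+s)=q(s)$ on $[\frac12,1]$. Then this holds for all
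$s>0$, so $q$ extends analytically through $0$. A nonzero polynomial in
$s\frac d{ds}$ annihilates $\mathcal F$, so only finitely many Taylor
coefficients of $q$ at $0$ are nonzero. Thus $q$ and $p$ are polynomials.
Let $\mathcal F_0$ be the subspace of polynomials in $\mathcal F$. Since
$\mathcal F$ is finite-dimensional, there is $c_4$ such that
$$
\inf_{p_0\in\mathcal F_0}\,\max_{[1,2]}|p-p_0|\le
c_4\max_{s\in[1/2,1]}|p(1+s)-q(s)|\qquad\text{for all }p,q\in\mathcal F .
$$
Apply this to $p(s)=p_{s_1}(\delta s)$ and $q(s)=p_{s_1+\delta}(\delta s)$, with
$2\delta\le s_0$. By \eqref{expansion} the right side is $O(\delta^{S-1})$.
Hence on $[s_1+\delta,s_1+2\delta]$ the function $F$ is within
$O(\delta^{S-1})$ of a polynomial of bounded degree.

Therefore the finite differences of $F$ of some fixed order greater than $S$,
with step $\delta$, are $O(\delta^{S-1})$. A bounded continuous function with
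this property has bounded derivatives of all orders less than $S-1$, with bounds
depending only on the constants involved \cite{DL}. Since $r$ is arbitrary,
$Y^l(\phi\circ h)$ is a bounded function for every root vector $Y$ and every $l$.

We now use the subelliptic regularity theorem \cite[Theorem 2.1]{KS2}. It
concerns smooth line fields whose iterated brackets span the tangent bundle, with
the span of brackets up to each length of constant dimension. It states that a
function whose derivatives of all orders along each of these fields are locally
in $L^2$ is $C^\infty$. Bases of the root spaces give such fields on $X$. Hence
$\phi\circ h$ is smooth for every $\phi$, and so $h$ is smooth.

The derivative $Dh:TX\to h^*T\mathcal N$ is an equivariant bundle map, so it has
constant rank by \eqref{morphism}. A smooth bijection of constant rank is a
diffeomorphism. This proves Theorem \ref{smooth}. \qed

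\subsection{The smooth case of Theorem \ref{main}, and Corollary \ref{weyl}}

Let $E$ be a $C^\infty$ extension. The flat bundle $E_\rho=G\times_\rho\R^d$
carries the smooth action $a[g,v]=[\exp(a)g,c(a)v]$. By \eqref{C}, $C$ is an
invariant H\"older section of the smooth bundle $\mathrm{Hom}(E_\rho,E)$. Theorem
\ref{smooth}, applied to the total space of this bundle, shows that $C$ is
smooth. This completes the proof of Theorem \ref{main}.

For the corollary, let $h:X\to M\backslash X\to\mathcal N$ be the projection
followed by the conjugacy. Anosov elements form an open set, so we can choose one
that is regular, say $a$. For small $u\in N_a$, the forward orbit of $h(ux)$
stays close to that of $h(x)$ and is asymptotic to it. So $h(ux)$ lies on the
local strong stable manifold of $h(x)$.

The same holds after $n$ backward iterates, with $n$ proportional to
$\log(1/|u|)$. Uniform contraction then shows that $h$ is H\"older along $N_a$.
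Likewise it is H\"older along $N_{-a}$, and it is Lipschitz along $L$. Hence $h$
is H\"older. By Theorem \ref{smooth}, the conjugacy is a smooth bijection of
constant rank, and so a diffeomorphism. \qed

\end{document}
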